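# The genus threshold for infinitely many Lagrangian fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Capovilla-Searle and Casals showed that Newton polytopes of augmentations in characteristic 2 distinguish infinitely many Lagrangian fillings of two Legendrian links. The smaller link has fillings of genus one. We show that Newton polytopes detect every infinite family of such augmentations for links without chords of negative degree, and that genus one is optimal. For disks we prove a stronger, geometric statement: every Legendrian knot bounds only finitely many Lagrangian disks up to Hamiltonian isotopy. This solves a problem of Casals and Ng.

## 1. Introduction

Let $\lambda_{\rm st}$ be the radial Liouville form on $(\mathbb C^2,\omega)$. "At infinity" means outside a compact set. A *filling* of a Legendrian link $\Lambda\subset S^3$ is a properly embedded Lagrangian surface that equals the cone over $\Lambda$ at infinity, and on which $\lambda_{\rm st}$ has a compactly supported primitive. Fillings are *equivalent* if they differ by a compactly supported Hamiltonian isotopy. A connected oriented filling has *type* $(g,b)$ if it has genus $g$ and $\Lambda$ has $b$ components.

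Let $P$ consist of one base point on each component of $\Lambda$. Let $\mathcal A(\Lambda)$ be the Legendrian contact dg-algebra over $\mathbb F_2$, generated by the Reeb chords of $\Lambda\subset\mathbb R^3$ and by $t_1^{\pm1},\dots,t_b^{\pm1}$. A connected oriented filling $L$ induces an augmentation [EHK, CN]
$$\varepsilon_L:\mathcal A(\Lambda)\to\mathbb F_2[H_L],\qquad H_L=H_1(L,P;\mathbb Z).$$
For a cycle $\rho$, let $\operatorname{Newt}(L,\rho)$ be the Newton polytope of $\varepsilon_L(\rho)$, up to affine isomorphism of lattices. It depends only on the equivalence class of $L$.

### Previous results

Casals and Gao [CG] found the first links with infinitely many fillings. Casals and Ng [CN] found examples of types $(1,2)$ and $(2,1)$, which to my knowledge are still the smallest.

The main theorem of Capovilla-Searle and Casals [CC, Theorem 1.1] concerns two links from [CN], $\Lambda(\beta_{11})$ and $\Lambda_1$. For each, it gives an infinite orbit of fillings under a Legendrian loop, distinguished by the Newton polytopes of one chord. The fillings of $\Lambda(\beta_{11})$ have type $(1,2)$.

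In genus zero, the standard unknot has one filling [EP] and the standard Hopf link has two oriented fillings [Th]. There are knots with arbitrarily many disk fillings [LT, CP]. Casals and Ng [CN, §1.2] pose the "outstanding problem" of constructing a knot with infinitely many smoothly isotopic, inequivalent disk fillings, or showing that none exists.

### New results

**Theorem A.**

1. Suppose $\mathcal A(\Lambda)$ is $\mathbb Z$-graded with no chords of negative degree. Put $\rho_\Lambda=\prod_x(1+x+x^2)$, where $x$ runs over the $t_i$ and the chords of degree 0. Consider any family of connected oriented fillings inducing graded augmentations. It induces infinitely many augmentations, up to isomorphisms of the lattices $H_L$, if and only if $\operatorname{Newt}(L,\rho_\Lambda)$ takes infinitely many values on it.
2. For every Legendrian link and every cycle $\rho$, the invariant $\operatorname{Newt}(L,\rho)$ takes only finitely many values on connected oriented fillings of genus zero.
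3. If $g\ge1$ and $(g,b)\ne(1,1)$, some link has infinitely many smoothly isotopic fillings of type $(g,b)$ that are distinguished by the Newton polytopes of one cycle.

Thus, for $(g,b)\neq(1,1)$, Newton polytopes distinguish an infinite family of type $(g,b)$ for some link **if and only if $g\ge1$**. Part (1) extends the detection of infinite families in [CC] from two orbits to arbitrary families. Part (2) is the converse to their theorem. Part (3) is a short deduction from their theorem.

The main new result shows that for disks the finiteness holds for the fillings themselves.

**Theorem B.** Every Legendrian link in $S^3$ has only finitely many equivalence classes of fillings whose components are all disks.

This answers the problem of Casals and Ng in the negative, even without the smooth isotopy condition. Since an orientable filling of a knot satisfies $tb=2g-1$ [Ch], a knot with $tb=-1$ has only finitely many orientable fillings. By [LT, CP], there is no bound independent of the knot.

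I do not settle type $(1,1)$. For connected genus-zero fillings with $b\ge2$, I prove finiteness only for the polytopes.

Sections 2–4 prove Theorem B. All disk fillings of $\Lambda$ share a common neighbourhood $Z$ with concave boundary. Concavity forces Gromov's holomorphic foliations to subconverge on $Z$, and sufficiently close foliations give equivalent disks. Perturbing a Lagrangian plane to a symplectic one goes back to [EP]. Carving out a Lagrangian disk appears in [CET], and [MT] passes from symplectic to Lagrangian disks at the level of existence. Section 5, which is independent, proves Theorem A.

## 2. A common neighbourhood for all disk fillings

### 2.1 The model

On $T^*\mathbb R^2$ write $q=re^{i\vartheta}$ and $\bar qp=\nu+i\mu$, where $q,p\in\mathbb C$. Use the Liouville form $\lambda_N=-p\cdot dq-2q\cdot dp$. Its differential and Liouville field are
$$\sum_j dp_j\wedge dq_j=d\nu\wedge d\log r+d\mu\wedge d\vartheta,\qquad V=2q\,\partial_q-p\,\partial_p.$$
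With $G=|p|^2\sqrt{1+r^2}$, we have
$$V\mu=\mu,\qquad V\log r=2,\qquad VG=-2G/(1+r^2).$$

Let $N$ be the disjoint union of $b$ copies of the $V$-invariant set $\{r|p|^2<\delta\}$. On $\{r=1\}$, the form $\lambda_N=\mu\,d\vartheta-2\,d\nu$ is the standard contact form of a 1-jet space. For small $\delta$, the Legendrian neighbourhood theorem therefore gives an embedding
$$j_\infty:N\cap\{q\ne0\}\to\mathbb C^2\setminus0$$
that preserves Liouville forms and takes the zero section to the cone over $\Lambda$.

Choose $h(r)$ with $h=r^2$ near $0$, with $h=\sqrt r$ for $r\ge1$, and with $h'>0$ for $r>0$. For small $\kappa>0$, put
$$F=p-i\kappa h(r)q/r^2,\qquad S=\{F=0\}\subset\{G<\delta/4\}.$$
The symplectic form restricts to $\kappa h'\,dr\wedge d\vartheta$ on $S$, so $S$ is a union of symplectic planes. It is tangent to $V$ for $r\ge1$. Hence $j_\infty$ identifies its ends with those of the cone over a transverse link $K$.

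Let $(z,w)$ be the coordinates on $\mathbb C^2$, and write $\omega=\omega_z+\omega_w$. We may assume:

**(E)** On the cone over $K$ we have $\frac12<|z/w|<2$, and both $\omega_z$ and $\omega_w$ are positive.

To arrange this, put $z'=(z+w)/\sqrt2$ and $w'=(z-w)/\sqrt2$. By [Be], a contact isotopy makes $K$ a closed braid with $d\arg z'>0$. The images of its cone under $(z',w')\mapsto(z',aw')$, for $0<a\le1$, are symplectic cones, so they give a transverse isotopy. They satisfy (E) for small $a$. A contact isotopy extends to a Hamiltonian isotopy of $\mathbb C^2$ that is homogeneous at infinity, so moving $\Lambda$ in this way does not change the number of fillings.

**Lemma 2.1.** Let $D$ be a filling of $\Lambda$ by disks. There are a primitive $\lambda_D$ of $\omega$, equal to $\lambda_{\rm st}$ at infinity, and an open embedding $j_D:N\to\mathbb C^2$ with $j_D^*\lambda_D=\lambda_N$. The embedding takes the zero section to $D$ and equals $j_\infty$ for large $r$.

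*Proof.* Choose a diffeomorphism from the zero section to $D$ that equals $j_\infty$ for large $r$. The relative Weinstein neighbourhood theorem extends it to a symplectic embedding $j$ of $\{G<2\delta'\}$, for small $\delta'$, that still equals $j_\infty$ for large $r$.

Each component of $D$ is a plane, so $\lambda_N-j^*\lambda_{\rm st}=dH$ with $H=0$ for large $r$. Cut off $H$ in the region $\delta'<G<2\delta'$, and add the differential of its push-forward to $\lambda_{\rm st}$. This defines $\lambda_D$.

For large $r_1$, the maps $j$ and $j_\infty$ together embed $\{G<\delta'\}\cup\{r>r_1\}\subset N$, preserving Liouville forms. This set is forward invariant, and every orbit in $N$ enters it. Extend the embedding by requiring it to commute with the Liouville flows. ∎

### 2.2 The neighbourhood

Suppose, for a contradiction, that $D_0,D_1,\dots$ are pairwise inequivalent fillings by disks. Let $X_n$ be a copy of $\mathbb C^2$ containing $D_n$, with Liouville form $\lambda_n=\lambda_{D_n}$. Let $\mathcal B_n\subset X_n$ be the open set of points whose forward Liouville orbits are unbounded. It is a copy of the symplectization of $S^3$.

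Identify $N$ with its image in $X_0$, and put $O=\mathcal B_0\cup N$. By van Kampen's theorem, $O$ is simply connected.

The identity at infinity extends along the flows to an isomorphism $\mathcal B_0\to\mathcal B_n$. This agrees with $j_{D_n}$ on $N\cap\{q\ne0\}$, and $j_{D_n}(\{q=0\})$ misses $\mathcal B_n$. So the two maps combine to an open embedding $O\to X_n$. It preserves Liouville forms, is the identity at infinity, and takes $D_0$ to $D_n$.

From now on we regard $O$ as a subset of every $X_n$, with Liouville form $\lambda$ and Liouville field $V$. The coordinates $(z,w)$ on $O$ are those of $X_0$.

Choose a positive function $\ell$ on $\mathbb C^2\setminus0$, homogeneous of degree 2, that equals $\mu\circ j_\infty^{-1}$ near the cone over $K$. Set $\ell(0)=0$. Choose $\ell_1$ so large that on $\{\ell\ge\ell_1\}\subset X_0$ we have $\lambda=\lambda_{\rm st}$, and $\ell=\mu$ near $S$. Then $V\ell=\ell$ on that set.

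The field $V$ points strictly outward along both faces of
$$\{\ell\le2\ell_1\}\setminus\{G<\delta/3\}.$$
Smooth this set using a regularized maximum of the two defining functions. We obtain a compact domain $W_0$ with $V$ outward along its boundary. Its closed complement $Z=X_0\setminus\operatorname{int}W_0$ satisfies
$$D_0\cup S\subset\operatorname{int}Z,\qquad Z\subset\{\ell>\ell_1\}\cup\{G<\delta/2\}\subset O.\tag{1}$$
Thus
$$X_n=W_n\cup Z,$$
where each $W_n$ is a compact Liouville domain and $Z$ is independent of $n$.

### 2.3 The symplectic planes determine the Lagrangian disks

**Proposition 2.2.** Suppose a symplectomorphism $\Psi:X_n\to X_m$ is the identity at infinity and satisfies $\Psi(S)=S$. Then $D_n$ and $D_m$ are equivalent.

*Proof.* **Step 1: making $\Psi$ the identity near $S$.** The group of compactly supported area-preserving diffeomorphisms of a plane is connected. A compactly supported Hamiltonian correction therefore makes $\Psi|_S$ the identity.

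The normal derivative is then a compactly supported map $S\to Sp(2,\mathbb R)$. It is null-homotopic because $\pi_2Sp(2,\mathbb R)=0$. We remove it using Hamiltonians that are quadratic in the normal directions.

Now $\Psi$ is tangent to the identity along $S$. Near $S$ it has a generating function that vanishes to third order along $S$ and vanishes at infinity. Cutting this off makes $\Psi$ the identity near $S$.

Hence $\Psi$ is the identity on $Z\setminus Q$ for some compact $Q\subset Z\setminus S$. For $i=n,m$, put $Q_i=W_i\cup Q$. Then $\Psi(Q_n)=Q_m$.

**Step 2: a Liouville field with a pole along $S$.** On $N\setminus S$, let $\theta=\arg F$ and define $\xi$ by $\iota_\xi\omega=d\theta$. With $\eta=\mu-\kappa h(r)$, we have $\theta=\vartheta+\arg(\nu+i\eta)$. Direct computation gives
$$\xi\mu=1,\qquad \xi\log r=\frac{\eta}{\nu^2+\eta^2},\qquad \xi|F|^2=-\frac{2\kappa h'(r)}{r}<0.\tag{2}$$

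The meridians of $S$ generate $H_1(N\setminus S)$ and $H_1(O\setminus S)$, and they form a basis of each $H_1(X_i\setminus S)$. So $d\theta$ extends from $\{G\le\delta/2\}\setminus S$ to a closed form on $X_0\setminus S$. That form in turn extends from a neighbourhood of $Z\setminus S$ to a closed form $\beta_i$ on $X_i\setminus S$.

Let $V_c=V+c\xi$ denote the Liouville field of $\lambda_i+c\beta_i$. Near $Z$ it is independent of $i$.

Choose $\ell_2>2\ell_1$ with $Q\subset\{\ell<\ell_2\}$. The function $\xi\ell$ is bounded on $Z\cap\{\ell_1\le\ell\le\ell_2\}\setminus S$, because it equals 1 near $S$. Fix $c>0$ so small that $V_c\ell\ge\ell_1/2$ on this set and $V_c$ points out of $W_i$. Put
$$\Omega_i=W_i\cup\big(Z\cap\{\ell<\ell_2\}\setminus S\big).$$
By (2), $V_c|F|^2<0$ near $S\cap\{\ell\le\ell_2\}$, so backward orbits stay away from $S$. The backward flow $\varphi_i^t:\Omega_i\to\Omega_i$ is therefore defined for all $t\ge0$.

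We claim that every backward orbit enters $\operatorname{int}W_i$. Otherwise it eventually stays in $Z\cap\{\ell\le\ell_1\}$, which by (1) is a compact subset of $\{G<\delta/2\}$. There $V_c\mu=\mu+c$, so $\mu\to-c$ along the backward orbit. Once $\mu\le-2c/3$, we have $|\eta|\ge2c/3$, and (2) gives
$$V_c\log r\ge2-c/|\eta|\ge1/2.$$
Thus $r\to0$ and $|p|\ge|\mu|/r\to\infty$, contradicting compactness.

So we can choose $T>0$ with $\varphi_i^T(Q_i)\subset\operatorname{int}W_i$ for $i=n,m$.

**Step 3: conjugation.** The identity of $Z$ extends along the backward flows to a symplectomorphism
$$I:\ Z\cup\bigcup_{t\ge0}\varphi_n^t(\partial Z)\longrightarrow Z\cup\bigcup_{t\ge0}\varphi_m^t(\partial Z).$$
Define
$$\widetilde\Psi=\begin{cases}\varphi_m^T\circ\Psi\circ(\varphi_n^T)^{-1}&\text{on }\varphi_n^T(\Omega_n),\\ I&\text{on }X_n\setminus\varphi_n^T(Q_n).\end{cases}$$
These two open sets cover $X_n$. The formulas agree on the overlap because $\Psi$ is the identity outside $Q_n$. The same formulas for $\Psi^{-1}$ give an inverse. The conformal factors of the two flows cancel, so $\widetilde\Psi$ is a symplectomorphism.

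It is the identity on $Z$. Hence it is a compactly supported symplectomorphism of $\mathbb C^2$ taking $D_n$ to $D_m$. Gromov proved that $\operatorname{Symp}_c(\mathbb C^2)$ is contractible [Gr; MS, §9.5], so $\widetilde\Psi$ is Hamiltonian. ∎

We also need a form of Moser's lemma.

**Lemma 2.3.** Let $\omega_t$ be a path of symplectic forms on $\mathbb R^4$, and let $S_t$ be an isotopy of properly embedded $\omega_t$-symplectic surfaces. Suppose both are independent of $t$ outside a compact set. Then a compactly supported diffeomorphism takes $(\omega_0,S_0)$ to $(\omega_1,S_1)$.

*Proof.* By isotopy extension, assume $S_t=S_0$. Since $H_c^2(\mathbb R^4)=0$, write $\dot\omega_t=d\alpha_t$ with $\alpha_t$ compactly supported. Add differentials of compactly supported functions with prescribed normal derivative, so that $\alpha_t$ vanishes on $(TS_0)^{\omega_t}$. The Moser vector field is then tangent to $S_0$. ∎

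## 3. Compactness of Gromov's foliations on $Z$

### 3.1 The foliations

Choose $R$ so that the open polydisk $\Pi=\{|z|,|w|<R\}\subset X_0$ contains $W_0$ and the closure of the non-conical part of $S$. Put
$$S^\circ=S\cap\{\min(|z|,|w|)<R+1\}.$$
By (E), this set is bounded. Fix an $\omega$-compatible almost complex structure $J$ on $Z$ with the following properties.

- On a collar of $\partial Z$ disjoint from $S$, where $\lambda=e^s\alpha$ with $s\ge0$, we have $\alpha\circ J=ds$.
- Outside $\Pi$, $J$ preserves the tangent planes of the horizontal and vertical lines. At infinity it is standard.
- $S^\circ$ is $J$-holomorphic.

The last two conditions are compatible. By (E), outside $\Pi$ the plane $TS$ is the graph of an orientation-preserving isomorphism $\tau$ from the $z$-plane to the $w$-plane. Along $S^\circ\setminus\Pi$ take $J=i\oplus\tau i\tau^{-1}$. All remaining choices are contractible.

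Extend $J$ to a compatible $J_n$ on $X_n$. Add the two spheres $\{z=\infty\}$ and $\{w=\infty\}$ of $\mathbb P^1\times\mathbb P^1$, obtaining $\bar Z\subset\bar X_n$.

Choose an area form $\sigma$ on $\mathbb P^1$ that is standard on the disk of radius $R+1$. Replace $\omega$ by $\sigma\oplus\sigma$ on $\bar Z\setminus\Pi$. This gives a symplectic form on $\bar X_n\cong S^2\times S^2$ compatible with $J_n$. The two added spheres have equal area and generate $H_2$, so their classes admit no bubbling.

By Gromov's theorem [Gr, 2.4.A₁; MS, §9.4], there is a diffeomorphism
$$\phi_n=(u_n,v_n):\bar X_n\to\mathbb P^1\times\mathbb P^1$$
such that the fibres of $u_n$ and $v_n$ are the $J_n$-spheres in these two classes. Normalize it by $u_n=z$ on $\{w=\infty\}$ and $v_n=w$ on $\{z=\infty\}$. Coordinate lines that miss $\Pi$ are fibres, so
$$u_n=z\ \text{ on }\{|z|\ge R\},\qquad v_n=w\ \text{ on }\{|w|\ge R\}.\tag{3}$$

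**Lemma 3.1.** Some symplectomorphism $X_n\to\mathbb C^2$ is the identity at infinity and takes $S$ to $\phi_n(S)$.

*Proof.* The forms $u_n^*\omega_z$ and $v_n^*\omega_w$ have transverse complex lines as kernels. They are nonnegative on complex lines, as one checks at infinity and extends by connectedness. So $\phi_n^*\omega$ tames $J_n$. By (3), $\phi_n$ is the identity near $S\setminus S^\circ$.

Also $\phi_n-\mathrm{id}$ tends to 0 in the Euclidean $C^1$ norm at infinity. Indeed, where $|z|\le R\le|w|$, we have $v_n=w$, and $u_n-z$ is a smooth function of $(z,1/w)$ that vanishes at $1/w=0$. The region $|w|\le R\le|z|$ is symmetric.

Cut off $\phi_n-\mathrm{id}$ far out. This gives a diffeomorphism $\phi_n'$ that is the identity at infinity and equals $\phi_n$ near $S$. The forms $(1-t)\omega+t\phi_n'^*\omega$ tame $J_n$ where $\phi_n'=\phi_n$, and are close to $\omega$ elsewhere. So they are symplectic, and they are positive on $S$. Apply Lemma 2.3. ∎

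### 3.2 The limit

Put $U=\bar Z\setminus\partial Z$. A *curve* means a closed $J$-holomorphic subvariety of $U$, with positive multiplicities on its irreducible components. We use two standard facts.

**Compactness** [Ta, Proposition 3.3; Hu, §2.4]. A sequence of curves of bounded area has a subsequence converging to a curve, both as currents and as point sets on compact subsets.

**Positivity of intersections** [MS, Appendix E]. Distinct irreducible curves meet in isolated points of positive multiplicity. The multiplicity is 1 exactly when both curves are smooth and transverse there.

The intersection number in a small ball about an isolated intersection is stable under this convergence. It can be computed by integrating a cut-off Thom form of the diagonal over the product of the two curves.

**Proposition 3.2.** After passing to a subsequence, $(u_n,v_n)$ converges locally uniformly on $U$ to an injective map $(u,v)$. Each $A_c=u^{-1}(c)$ is an irreducible curve, and $u_n^{-1}(c_n)\cap U\to A_c$ whenever $c_n\to c$. The same holds for $B_d=v^{-1}(d)$. Wherever $A_c$ and $B_d$ meet, they are smooth and transverse.

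*Proof.* **Every irreducible curve meets one of the two added spheres.** Suppose $C$ does not. Remove the part of $C$ in $\{s<s_0\}$, where $s_0>0$ is a small regular value. What remains is a nonempty compact curve $C'\subset Z$ with boundary in $\{s=s_0\}$.

If $e$ is its outward conormal, then $Je$ orients its boundary, and $\lambda(Je)=e^{s_0}ds(e)\le0$. Hence
$$0<\int_{C'}\omega=\int_{\partial C'}\lambda\le0,$$
which is absurd. This is the integrated maximum principle of [AS, Lemma 7.2].

**Limits of fibres are irreducible.** The fibres have fixed area. Let $C$ be a limit of curves $u_{n_k}^{-1}(c_k)\cap U$ with $c_k\to c$. If $|c|>R$, then $C$ is a vertical line by (3).

Otherwise $C$ misses $\{|z|>R\}$. By stability, its intersection number with $\{w=\infty\}$ is 1, attained at $(c,\infty)$. Every component of $C$ must meet that sphere. So $C$ is irreducible and has multiplicity one.

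If two such limits, taken along the same indices $n_k$, have a common point, then they coincide. Otherwise positivity and stability would force distinct fibres of $u_{n_k}$ to meet.

**Convergence.** Suppose $x_k,y_k\to x\in U$, with $u_{n_k}(x_k)\to c$ and $u_{n_k}(y_k)\to c'$. Subsequential limits of the fibres through $x_k$ and $y_k$ both contain $x$. They therefore coincide, and $c=c'$. So the maps $u_n$ are locally equicontinuous, and likewise the $v_n$. Arzelà–Ascoli gives the limit $(u,v)$.

A subsequential limit $C$ of $u_n^{-1}(c_n)\cap U$ lies in $u^{-1}(c)$. Conversely, let $u(x)=c$. Along a further subsequence, the fibres through $x$ converge to a curve containing both $x$ and $(c,\infty)$. That curve must be $C$. Hence $C=A_c$, and the whole sequence converges.

Finally, a fibre of $u_n$ meets a fibre of $v_n$ once. By stability, the total intersection multiplicity of $A_c$ and $B_d$ is at most 1. This gives both injectivity and transversality. ∎

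From now on, $u_n,v_n,u,v$ denote the restrictions to $S$. By (3), their convergence is uniform.

**Lemma 3.3.** After passing to a subsequence, there are disjoint finite sets $E_u,E_v\subset S$ with the following property. Every point of $S\setminus E_u$ has a neighbourhood on which $u$ is injective and $u_n$ is an orientation-preserving embedding for all large $n$. The same holds for $v$ and $E_v$.

*Proof.* No $A_c$, and no fibre of $u_n$, contains an open subset of $S$. For $|c|>R$ this follows from (E). For $|c|\le R$, unique continuation would put a whole component of $S^\circ$ in the curve. But each such component reaches $\{|z|>R\}$, which the curve misses.

So $u$ and $u_n$ have discrete fibres. By positivity, $u_n$ has positive local degrees, and its critical points are exactly the points of local degree at least 2. By Stoïlow's theorem, the proper map $u_n:S\to\mathbb C$ is a branched covering. Its degree is independent of $n$ by (3). Riemann–Hurwitz therefore bounds the number of its critical points.

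Pass to a subsequence along which these points converge to a finite set $E_u\subset S^\circ$. Define $E_v$ in the same way.

At $x\in E_u$, stability shows that $A_{u(x)}$ meets $S$ with multiplicity at least 2. It is smooth at $x$ by Proposition 3.2, so it is tangent to $S$. At $x\in E_v$, the same holds for $B_{v(x)}$. These two curves are transverse, so $E_u\cap E_v=\varnothing$.

Let $x\notin E_u$. Choose a closed disk $\Delta\subset S\setminus E_u$ about $x$ with $u(x)\notin u(\partial\Delta)$. Choose an open disk $\Delta'$ about $u(x)$ whose closure misses $u(\partial\Delta)$. For large $n$, the map
$$u_n:\Delta\cap u_n^{-1}(\Delta')\to\Delta'$$
is a proper local diffeomorphism, hence a trivial covering. A fixed small connected neighbourhood of $x$ lies in one sheet, so $u_n$ embeds it.

Suppose two points of this neighbourhood had the same value under $u$. Take small disjoint disks about them whose boundaries miss that fibre. By degree, both of their images under $u_n$ contain that value for large $n$. This is impossible. ∎

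## 4. Proof of Theorem B

We first record a standard fact about surfaces.

**Lemma 4.1.** Suppose orientation-preserving smooth embeddings $u_n$ of a neighbourhood of a point $x$ into $\mathbb C$ converge uniformly to an injective map $u$. On a fixed smaller neighbourhood, $u_n$ and $u_m$ are joined by smooth isotopies of embeddings whose uniform distance from $u$ tends to 0 as $n,m\to\infty$.

*Proof.* Assume $u(x)=0$ and fix a small closed round disk $\Delta$ about 0. By degree, $\Delta$ lies in the image of $u_n$ for large $n$. The embeddings $k=u_m\circ u_n^{-1}:\Delta\to\mathbb C$ converge uniformly to the inclusion. It suffices to join them to the inclusion by uniformly small isotopies.

Let $f:\Delta\to k(\Delta)$ be the Riemann map with $f(0)=0$ and $f'(0)>0$. It is a diffeomorphism of closed disks, and it is uniformly close to the identity by Radó's theorem [Po, Theorems 2.11 and 3.6]. The Schwarz lemma, applied to $f-\mathrm{id}$, shows that the embeddings $y\mapsto f(sy)/s$, for $0\le s\le1$, are also close to the identity. They join $f$ to a dilation by a factor close to 1.

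It remains to treat $f^{-1}k$, a diffeomorphism of $\Delta$ close to the identity. Interpolate linearly on the boundary circle and straighten a thin collar. This small isotopy makes it the identity near $\partial\Delta$. Conjugating by dilations keeps it close to the identity and shrinks its support into a tiny disk. There it is isotopic to the identity by Smale's theorem. ∎

**Proposition 4.2.** For large $n$ and $m$, a compactly supported symplectomorphism of $\mathbb C^2$ takes $\phi_n(S)$ to $\phi_m(S)$.

*Proof.* We change one coordinate at a time.

Near each point of $E_v$, Lemmas 3.3 and 4.1 give a small isotopy from $u_n$ to $u_m$. Using fixed cutoff functions, patch these isotopies with the linear homotopy elsewhere. We obtain smooth maps $u^t:S\to\mathbb C$ from $u_n$ to $u_m$ such that:

- $u^t$ is an orientation-preserving embedding on a fixed neighbourhood of each point of $E_v$;
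- $u^t=z$ outside a fixed compact set;
- $\sup_t\|u^t-u\|_{C^0}\to0$ as $n,m\to\infty$.

For large $n,m$, every map $(u^t,v_n)$ is injective. Otherwise we find pairs of distinct points with equal images, along a sequence with $n,m\to\infty$. These points stay bounded, because the maps are uniformly bounded on compact sets and equal the inclusion outside a fixed compact set. Since $(u,v)$ is injective, they subconverge to a common point. But every point has a fixed neighbourhood on which either $u^t$ or $v_n$ is injective. This is a contradiction.

Fix large $n,m$, and put $\omega^a=a\omega_z+\omega_w$ for $a>0$. The form $v_n^*\omega_w$ is nonnegative on $S$, and positive outside the chosen neighbourhoods of $E_v$. The form $(u^t)^*\omega_z$ is positive on those neighbourhoods and at infinity. By compactness, all the maps $(u^t,v_n)$ are $\omega^a$-symplectic embeddings once $a$ is small.

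In the same way, $(u_m,v_n)$ is joined to $(u_m,v_m)$ through $\omega^a$-symplectic embeddings once $a$ is large.

The three maps $(u_n,v_n)$, $(u_m,v_n)$ and $(u_m,v_m)$ are $\omega^a$-symplectic for every $a>0$, because their two Jacobians are nonnegative and never vanish together. So we may change $a$ while pausing at these maps. This gives a path of $\omega^{a(t)}$-symplectic surfaces $S_t$ from $\phi_n(S)$ to $\phi_m(S)$, fixed at infinity, with $a(0)=a(1)=1$.

Let $L_a(z,w)=(\sqrt a\,z,w)$, so that $L_a^*\omega=\omega^a$. By (E), $L_a$ takes the cone over $K$ to the cone over a transverse link $K_a$. Extend the transverse isotopy $K_a$ to a contact isotopy, lift it to the symplectization, and cut off its Hamiltonian near the origin. We obtain symplectomorphisms $\psi_a$, with $\psi_1=\mathrm{id}$, that take the end of the cone over $K$ to that over $K_a$.

The surfaces $\psi_{a(t)}^{-1}L_{a(t)}(S_t)$ are $\omega$-symplectic, agree at infinity, and join $\phi_n(S)$ to $\phi_m(S)$. Apply Lemma 2.3. ∎

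**Proof of Theorem B.** Take large $n\ne m$ in the subsequence. Lemma 3.1 and Proposition 4.2 give a symplectomorphism $X_n\to X_m$ that is the identity at infinity and preserves $S$. By Proposition 2.2, $D_n$ and $D_m$ are equivalent. This contradicts their choice. ∎

## 5. Proof of Theorem A

### 5.1 Part (1)

There are no elements of negative degree, so $\rho_\Lambda$ is a cycle. Let $\zeta\in\mathbb F_4\setminus\mathbb F_2$. For $f\in\mathbb F_2[H_L]$,
$$1+f+f^2=(f+\zeta)(f+\zeta^2),$$
and each factor has support $\{0\}\cup\operatorname{supp}f$. Newton polytopes add under multiplication. So the Newton polytope $Q_L$ of $\varepsilon_L(\rho_\Lambda)$ contains 0 and the support of $\varepsilon_L(x)$ for every $x$ in the product.

Suppose the $Q_L$ lie in finitely many affine classes. The origin is one of the finitely many lattice points of $Q_L$, so the pairs $(H_L,Q_L)$ lie in finitely many linear classes. Only finitely many polynomials over $\mathbb F_2$ are supported in a given polytope. Hence there are finitely many augmentations. The converse is immediate. ∎

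### 5.2 Part (2)

Let $k=\overline{\mathbb F}_2$. Grade $\mathcal A(\Lambda)$ modulo 2 using the orientation of $\Lambda$. Let $\mathrm{Aug}$ be the affine $k$-scheme, of finite type, of augmentations that vanish on odd chords.

Put $M=\widetilde H_0(P)$. Give each chord the weight in $M$ determined by the components containing its endpoints. The differential preserves weights, so $\Gamma=\operatorname{Hom}(M,k^*)$ acts on $\mathrm{Aug}$.

If $L$ has genus zero, its boundary circles identify $H_1(L)$ with $H=\mathbb Z^b/\mathbb Z(1,\dots,1)$. Choose a splitting $H_L=H\oplus M$, and put
$$T=\operatorname{Hom}(H,k^*)=\{t_1\cdots t_b=1\}.$$
Then $\varepsilon_L$ gives a $\Gamma$-equivariant map $T\times\Gamma\to\mathrm{Aug}$. Its composite with $t=(t_1,\dots,t_b)$ is the projection to $T$.

**Step 1: open sets attached to fillings.** Let $e$ be the number of odd chords. An augmentation $\varepsilon$ and a vector $\eta\in k^e$ determine a homotopic augmentation $\varepsilon^\eta$, with the same $t_i$, by
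$$\varepsilon^\eta(a)=\varepsilon(a)+\eta(\partial a).$$
Here $\eta$ is extended as an $(\varepsilon,\varepsilon^\eta)$-derivation. The formula is solved by induction on the length of chords and is polynomial in $(\varepsilon,\eta)$. We obtain a morphism
$$\Phi_L:T\times\Gamma\times\mathbb A^e\to\mathrm{Aug}.$$

The quotient of the Zariski tangent space $T_\varepsilon\mathrm{Aug}$ by the $\Gamma$-directions and the homotopy directions is $H^{\rm odd}\operatorname{Hom}_+(\varepsilon,\varepsilon)$. This follows from the definition of that complex in [NRSSZ].

We use the Seidel–Ekholm–Dimitroglou Rizell isomorphism: if $\varepsilon$ is induced by $L$ with a rank-one local system, then
$$H^*\operatorname{Hom}_+(\varepsilon,\varepsilon)\cong H^*(L;k)$$
as $\mathbb Z/2$-graded spaces. See [NRSSZ, Proposition 5.7], and [GR, §3] for local coefficients and arbitrary even Maslov number. The latter is written for connected $\Lambda$; its proof applies to links with a base point on each component.

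The quotient therefore has dimension $b-1$ at every point of $\Phi_L(T\times\Gamma\times0)$. The differential $dt$ kills the $\Gamma$-directions and the homotopy directions, and it is injective on the $b-1$ directions of $T$. So $d\Phi_L$ is onto the Zariski tangent space along $T\times\Gamma\times0$. Since the domain is smooth, both $\mathrm{Aug}$ and $\Phi_L$ are smooth at these points.

Let $U_L$ be the image of the smooth locus of $\Phi_L$. It is a smooth irreducible open subset of $\mathrm{Aug}$, and $t:U_L\to T$ is smooth and surjective. As $\mathrm{Aug}$ has finitely many irreducible components, we may restrict to fillings whose sets $U_L$ are dense in the same component.

**Step 2: finitely many divisors.** Decompose $\rho=\sum_\chi\rho_\chi$ by weight. Each $\rho_\chi$ is a cycle, so its value is unchanged by homotopies. Hence
$$\rho_\chi\circ\Phi_L(t,\gamma,\eta)=f_{L,\chi}(t)\,\gamma^\chi,\qquad f_{L,\chi}\in\mathbb F_2[H].$$
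Discard the weights for which $\rho_\chi$ vanishes on the chosen component. For the others, $f_{L,\chi}\ne0$ for all $L$ under consideration, and
$$\operatorname{div}(\rho_\chi)|_{U_L}=t^*\operatorname{div}(f_{L,\chi}).$$
This identity holds because it holds after smooth surjective pullback by $\Phi_L$.

By Noetherianity, finitely many sets $U_{L_1},\dots,U_{L_r}$ cover the union of all the $U_L$. For any $L$, the open sets $t(U_L\cap U_{L_i})$ cover $T$. On the $i$th of them, $f_{L,\chi}$ and $f_{L_i,\chi}$ have the same divisor. So $f_{L,\chi}$ divides $\prod_if_{L_i,\chi}$. This leaves finitely many possibilities up to monomials.

**Step 3: the monomials.** After a finite subdivision of the family, we may assume
$$f_{L,\chi}=t^{n_L(\chi)}f_{L_0,\chi},\qquad n_L(\chi)\in H,$$
for a fixed member $L_0$.

Suppose $\sum a_\chi\chi=0$. The rational function $\prod\rho_\chi^{a_\chi}$ equals $\prod f_{L,\chi}(t)^{a_\chi}$ on $U_L$. Comparing on $U_L\cap U_{L_0}$ gives $\sum a_\chi n_L(\chi)=0$. So $n_L$ defines a homomorphism $M'\to H$, where $M'\subset M$ is the span of the remaining weights.

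The restriction map $\operatorname{Hom}(M,H)\to\operatorname{Hom}(M',H)$ has finite cokernel. If $n_L$ and $n_{L'}$ have the same class in that cokernel, a shear of $H\oplus M$ takes $\varepsilon_L(\rho)$ to $\varepsilon_{L'}(\rho)$. So there are finitely many polynomials up to lattice isomorphism, and hence finitely many polytopes. ∎

### 5.3 Part (3)

By [CC, Theorem 1.1 and its proof], $\Lambda(\beta_{11})$ has fillings $L_n$ of type $(1,2)$ and a degree-0 chord $a_9$ whose Newton polytopes are triangles of pairwise different areas for $n\ge2$. These fillings are smoothly isotopic relative to the boundary [CN, §7.1].

One saddle joins the two components into the knot $\widetilde\Lambda$ of [CC, §3.4], giving type $(2,1)$. Connected sum with a filled max-$tb$ positive trefoil adds $(1,0)$ to the type. Connected sum with a filled standard Hopf link adds $(0,1)$. These operations reach every required type, and they preserve smooth isotopy.

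Each connected sum is a saddle applied to a split union. Place the two Lagrangian diagrams side by side and join them by one short crossing, of degree 0 for suitable Maslov potentials. Its positive quadrants lie in the unbounded region, so it is a proper contractible chord in the sense of [CN]. All links involved have chords only in degrees 0 and 1.

A saddle map sends the pinched chord to a new invertible variable $s$. It sends every other chord $a$ to $a$ plus a polynomial in shorter chords, with coefficients that are Laurent polynomials in $s$ and the base-point variables [EHK; CN, §4]. By induction on length, the induced map of commutative quotients is onto in degree 0 once the pinched chord is inverted.

Compose these maps and clear denominators. We obtain a degree-0 element $\rho$ of the final dg-algebra that maps to a monomial times $a_9$. It is a cycle, since there are no negative degrees.

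On the filling $L_n^+$ built from $L_n$, its value is a monomial times $\varepsilon_{L_n}(a_9)$; extra base points only change the monomial. The inclusion $H_1(L_n)\to H_1(L_n^+)$ is split injective, so the lattice areas of the triangles are preserved. The polytopes $\operatorname{Newt}(L_n^+,\rho)$ are therefore pairwise distinct. ∎
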